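\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=magenta,linkcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\renewcommand\geq{\geqslant}
\renewcommand\leq{\leqslant}
\newcommand\F{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\OO{\mathcal{O}}
\DeclareMathOperator{\mdr}{mdr}

\begin{document}
\title{Point sets with few connecting lines over prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a sharp incidence inequality for point sets in $\PP^k(\F_p)$, which shows that subspaces are the only obstruction to Beck's theorem over a prime field. In particular, $n$ points, at most two thirds of which lie on any hyperplane, span at least $\frac47\min\{n/3,p^{k-1}\}^2$ lines. This is optimal up to an absolute constant for all $n$, $k$ and $p$. We also show that a Sylvester--Gallai configuration spanning $\PP^k(\F_p)$ has at least $p^{k-9}$ points, and at least $p^{k-3}$ points when $p\geq 31$.

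\medskip
\noindent\textbf{Mathematics Subject Classification (2020)} 52C10, 14N20, 51E20
\end{abstract}

\section{Introduction}

Counting the lines that pass through at least two points of a finite set is one of the oldest problems of incidence geometry. By the theorems of Beck \cite{Beck} and Szemer\'edi--Trotter \cite{ST}, a set of $n$ real points which is not concentrated on a line has at least $cn^2$ such \emph{connecting lines}, and one of its points lies on at least $cn$ of them. Over $\mathbb C$ the same follows from the inequalities of Hirzebruch \cite{Hir} and Langer \cite{Lan}. Kelly \cite{Kelly} used Hirzebruch's inequality to show that a finite complex set with at least three points on each connecting line is planar. We refer to Kroeker and Lund \cite{KL} for recent results over $\mathbb C$ in all dimensions.

All these statements fail over the prime field $\F_p$, because $\PP^k(\F_p)$ has about $p^k$ points and only about $p^{2k-2}$ lines. This raises the problem of deciding whether dense subsets of subspaces are the only exceptions. If they are, then Beck's theorem holds for sets of up to $p^{k-1}$ points which are not concentrated on a hyperplane.

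The answer is known at the two ends of the range. For small sets, following work of Helfgott and Rudnev \cite{HR}, Stevens and de Zeeuw \cite{SdZ} proved Beck's theorem for $n\ll p^{7/8}$ in any field of characteristic $p$. We also recall a recent announcement by M.~Lewko, which we have not been able to check, of a planar Szemer\'edi--Trotter bound that would extend this range to $n\ll p$. We therefore claim no novelty for the order of magnitude in that range. For large sets, with $n\geq(1+\varepsilon)p^{k-1}$, the eigenvalue method produces a positive proportion of all lines, see \cite{Alon,LS}. To our knowledge the problem has remained open for $p\ll n\ll p^{k-1}$. The closest result there is due to Bhattacharyya, Dvir, Saraf and Shpilka \cite{BDSS}: if $n$ points span $\PP^k(\F_p)$ and each connecting line contains at least three of them, then for every $\varepsilon>0$
\begin{equation}\label{eqBDSS}
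k+1\leq (4+\varepsilon)\log_p n+\mathrm{poly}(p/\varepsilon).
\end{equation}

Our main result, Theorem \ref{main}, solves the problem for all $n$, $k$ and $p$ by a single inequality. We state it in Section 2, where we attach to a point set a line arrangement over $\overline{\F}_p$ and reduce the inequality to a lower bound for the degrees of its logarithmic derivations. This lower bound is proved in Section 3. A derivation of small degree gives a map from the plane to $\PP^k$ which contracts the lines to the given points. The degrees of the spans of the Frobenius iterates of this map then drop so fast that $k$ has to be small.

In Section 4 we list sets for which the inequality is an equality, and we deduce Beck's theorem and the weak Dirac theorem in $\PP^k(\F_p)$, see Corollary \ref{corBeck}. In Section 5 we replace the right hand side of \eqref{eqBDSS} by $\log_pn+10$, and by $\log_pn+4$ if $p\geq31$, see Theorem \ref{thmSG}. The coefficient of the logarithm is best possible. We do not treat finite fields which are not prime.

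\section{Point sets as line arrangements}

Let $p$ be a prime, let $k\geq2$, and set $U=\F_p^{k+1}$. Throughout, $A\subset\PP(U)=\PP^k(\F_p)$ is a set of $n\geq3$ points. We fix a representative in $U$ of each point and use the same letter for both. For a connecting line $L$ we write $m_L=|A\cap L|$. We denote by $t(A)$ the number of connecting lines, and we put
$$b(A)=\sum_L(m_L-1).$$
Counting pairs of points gives
\begin{equation}\label{eqPairs}
\sum_L m_L(m_L-1)=n(n-1).
\end{equation}
The number of lines through a point of $\PP^j(\F_p)$ is $N_j=1+p+\dots+p^{j-1}$. The following invariant is small when most of $A$ lies in a small subspace.

\begin{definition}
We set
$$\nu(A)=\min_\Pi\big(N_{\dim\Pi}+|A\setminus\Pi|\big),$$
where $\Pi$ runs over the subspaces of $\PP^k(\F_p)$ with $1\leq\dim\Pi\leq k$.
\end{definition}

Here is our main result.

\begin{theorem}\label{main}
Let $A\subset\PP^k(\F_p)$ be a set of $n\geq 3$ points and let $w=\min\{\nu(A),\,n/3+1\}$. Then
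$$b(A)\geq w(n-w)+w-1.$$
\end{theorem}

The proof needs some notions from the theory of line arrangements. Let $K=\overline{\F}_p$ and $S=K[x_1,x_2,x_3]$. Since $U$ is finite and $K$ is infinite, there is a $K$-linear map $\pi:U\otimes K\to S_1$ sending any three independent vectors of $U$ to independent linear forms. We fix such a map and write
$$\ell_u=\pi(u),\qquad H_u=\ker\ell_u\subset K^3,\qquad C_u=\PP(H_u),\qquad C=\bigcup_{u\in A}C_u\subset\PP^2_K.$$
Three of the lines $C_u$ are concurrent exactly when the corresponding points are collinear. Hence the singular points of $C$ correspond to the connecting lines $L$, and their multiplicities are the numbers $m_L$. We will use repeatedly that a form of degree less than $n$ which vanishes on $C$ is zero.

\begin{definition}
A vector $\theta\in S_r^3$ is a \textbf{logarithmic derivation} of degree $r$ if $\ell_u(\theta)$ is divisible by $\ell_u$ for all $u\in A$. We denote by $\mdr(C)$ the least degree of a logarithmic derivation which is not a multiple of the Euler derivation $x=(x_1,x_2,x_3)$.
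\end{definition}

Over $\mathbb C$, the next statement is a form of the inequality of du Plessis and Wall \cite{dPW}. In that setting it is paired in \cite{DP} with the lower bound on $\mdr$ from \cite{DS}. For the underlying vector bundle in arbitrary characteristic see \cite{CHMN}. We include a proof valid over $K$.

\begin{proposition}\label{propdPW}
For every real number $r$ with $0\leq r\leq\min\{\mdr(C),(n-1)/2\}$ one has
$$b(A)\geq n-1+r(n-1-r).$$
\end{proposition}

\begin{proof}
Let $T$ be the kernel of the map $\OO^3\to\bigoplus_u\OO_{C_u}$, $\theta\mapsto(\ell_u(\theta))_u$, of sheaves on $\PP^2_K$. It is reflexive, hence locally free, and $H^0(T(j))$ is the space of logarithmic derivations of degree $j$. For a fixed $u$, the map $\theta\mapsto\ell_u(\theta)/\ell_u$ splits off the Euler derivation. Thus $T=\OO(-1)\oplus E$, where $E$ has rank $2$ and $c_1(E)=1-n$.

The cokernel of our map is supported at the singular points of $C$. At a point of multiplicity $m$, in affine coordinates centered at that point, the image in degree $j$ is identified with the space of values of binary forms of degree $j+1$ at $m$ distinct directions. So the cokernel has length $\sum_{j\geq0}\max\{m-j-2,0\}=\binom{m-1}2$ there. By \eqref{eqPairs} its total length is $\binom n2-b(A)$, and
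$$\chi(T(j))=3\chi(\OO(j))-n(j+1)+\binom n2-b(A).$$
Put $c=b(A)-(n-1)$. Since $\chi(\OO(j-e))=\chi(\OO(j))-e(j+1)+\binom e2$, for all integers $e_1,e_2$ with $e_1+e_2=n-1$ we get
\begin{equation}\label{eqChi}
\chi(E(j))=\chi(\OO(j-e_1))+\chi(\OO(j-e_2))+e_1e_2-c.
\end{equation}

Assume first that $\mdr(C)\leq(n-1)/2$, and take $e_1=\mdr(C)$. By minimality, a non-zero section of $E(e_1)$ has a finite zero scheme $Z$. This gives an exact sequence
$$0\to\OO(-e_1)\to E\to\mathcal I_Z(-e_2)\to0.$$
By \eqref{eqChi} we have $c=e_1e_2+\deg Z\geq r(n-1-r)$.

Otherwise take $j=e_1=\lfloor(n-1)/2\rfloor$. Then $h^0(E(j))=0$ and, by Serre duality, $h^2(E(j))=h^0(E(e_2-3))=0$. Hence $\chi(E(j))\leq0$, and \eqref{eqChi} gives $c\geq e_1e_2+1>(n-1)^2/4\geq r(n-1-r)$.
\end{proof}

It is convenient to pass from derivations to differential forms. We identify linear forms with vectors by the standard pairing $\langle\ ,\ \rangle$ on $K^3$, and we write $\times$ for the cross product.

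\begin{definition}
A non-zero vector $\omega\in S_{r+1}^3$ is a \textbf{tangent form} of degree $r+1$ for $A$ if $\langle\omega,x\rangle=0$ and, for every $u\in A$, there is a polynomial $a_u$ on $H_u$ with $\omega|_{H_u}=a_u\ell_u$. A vector of polynomials is \textbf{primitive} if its entries have no common factor.
\end{definition}

By the exactness of the Koszul complex, $\langle\omega,x\rangle=0$ holds if and only if $\omega=x\times\theta$ for some $\theta\in S_r^3$, which is unique modulo multiples of $x$. Since
$$\ell_u\times(x\times\theta)=\ell_u(\theta)\,x-\ell_u(x)\,\theta,$$
a non-zero vector $x\times\theta$ is a tangent form if and only if $\theta$ is logarithmic. So the least degree of a tangent form is $\mdr(C)+1$.

The heart of the paper is the following result, proved in Section 3.

\begin{theorem}\label{key}
Assume that $A$ spans $\PP^k(\F_p)$, where $k\geq2$, and has a primitive tangent form of degree $r+1$ with $3r<n$. Then $r+1\geq N_k$.
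\end{theorem}

It determines $\mdr(C)$ whenever this number is less than $n/3$.

\begin{corollary}\label{corMdr}
For every set $A$ of $n\geq3$ points one has
$$\min\{\nu(A)-1,\ n/3\}\leq\mdr(C)\leq\nu(A)-1.$$
\end{corollary}

\begin{proof}
Suppose that $r=\mdr(C)<n/3$. Write a tangent form of degree $r+1$ as $g\omega'$, where $\omega'$ is primitive of degree $r'+1$. We have $r'\geq0$, because $\langle\omega',x\rangle=0$. Let $A'$ be the set of those $u\in A$ for which $\ell_u$ does not divide $g$. Then $\omega'$ is a tangent form for $A'$ and $|A\setminus A'|\leq r-r'$, so $|A'|>3r'$. If $A'$ lies on a line, let $\Pi$ be such a line. Otherwise let $\Pi$ be the span of $A'$. In both cases $N_{\dim\Pi}\leq r'+1$, trivially in the first one and by Theorem \ref{key} in the second. Hence $\nu(A)\leq(r'+1)+(r-r')=r+1$.

For the upper bound we use Moore determinants, the usual source of derivations over finite fields (compare \cite{Zie}). Let $\Pi$ be a subspace of dimension $j\geq1$ with a basis $u_0,\dots,u_j$, and set
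$$\omega_\Pi=\sum_{i=0}^j(-1)^i\det\big(\ell_{u_h}^{\,p^e}\big)_{0\leq e<j,\ h\neq i}\cdot\ell_{u_i}\in S^3_{N_j},$$
where the last factor is regarded as a constant vector. Up to a non-zero scalar, this vector does not depend on the basis. Moreover $\langle\omega_\Pi,x\rangle$ is a determinant with two equal rows, so it vanishes. Given $u\in\Pi$, choose the basis with $u_0=u$. On $H_u$ only the term $i=0$ survives. It is non-zero, since its determinant is a product of non-zero $\F_p$-linear combinations of $\ell_{u_1},\dots,\ell_{u_j}$. Hence $\omega_\Pi$ multiplied by the polynomial $\prod_{u\in A\setminus\Pi}\ell_u$ is a tangent form for $A$, of degree $N_j+|A\setminus\Pi|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Corollary \ref{corMdr} we have $w-1\leq\mdr(C)$. Also $w-1\leq n/3\leq(n-1)/2$. Proposition \ref{propdPW} with $r=w-1$ gives
$$b(A)\geq n-1+(w-1)(n-w)=w(n-w)+w-1.$$
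\end{proof}

\section{Tangent forms of small degree}

In this section we prove Theorem \ref{key}. So $A$ spans $\PP(U)$, and $\omega=x\times\theta$ is a primitive tangent form of degree $r+1$, with $3r<n$. Since $\omega$ is primitive, all the polynomials $a_u$ are non-zero. At a singular point of $C$ the vector $\omega$ is proportional to two independent linear forms, so it vanishes. As the lines $C_u$ are not concurrent, it follows that $r\geq1$.

We write $\partial_i=\partial/\partial x_i$ and $\partial_v=\sum v_i\partial_i$. The following observation will be used twice.

\begin{lemma}\label{lemQuad}
Let $q(v)$ be a quadratic form in $v=(v_1,v_2,v_3)$ whose coefficients are forms in $S$ of degree at most $r$. If $q$ vanishes on the span of $x$ and $\theta$ over the fraction field of $S$, then $q=0$.
\end{lemma}

\begin{proof}
This span is the kernel of the linear form $\langle\omega,v\rangle$, which therefore divides $q$ over the fraction field. Since $\omega$ is primitive, it divides $q$ in $S[v]$ by Gauss' lemma. But its coefficients have degree $r+1$.
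\end{proof}

In characteristic zero, the inflection curve shows that a foliation of degree $r\geq1$ has at most $3r$ invariant lines, see \cite{AGL,Per}. For a use of foliations to bound $\mdr$ over $\mathbb C$ see \cite{MSS}. The next lemma describes what the inflection argument yields in characteristic $p$.

\begin{lemma}\label{lemKill}
The integer $r$ is divisible by $p$, and $\theta$ can be chosen such that $\partial_v\omega=v\times\theta$ for all $v$. If $p$ is odd, then all second partial derivatives of $\omega$ vanish.
\end{lemma}

\begin{proof}
Let $q(v)=\langle\partial_v\omega,v\rangle=\sum_{i,j}v_iv_j\partial_i\omega_j$. If $x,v\in H_u$, then $\partial_v\omega$ is a multiple of $\ell_u$, so $q(v)=0$. Since $\theta$ maps $H_u$ to itself, the form $q(\theta)$ vanishes on $C$. It has degree $3r<n$, so $q(\theta)=0$.

Differentiating $\langle\omega,x\rangle=0$ gives $\langle\partial_v\omega,x\rangle=-\langle\omega,v\rangle$, and Euler's identity gives $\partial_x\omega=(r+1)\omega$. Therefore, for every scalar $\mu$,
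\begin{equation}\label{eqShift}
q(v+\mu x)=q(v)+\mu r\langle\omega,v\rangle.
\end{equation}
It follows that $q$ vanishes on the span of $x$ and $\theta$, so $q=0$ by Lemma \ref{lemQuad}. Now \eqref{eqShift} shows that $p$ divides $r$.

The equality $q=0$ says that the matrix $(\partial_i\omega_j)$ is alternating. So there is $\theta'\in S_r^3$ with $\partial_v\omega=v\times\theta'$ for all $v$. Then $\omega=(r+1)\omega=x\times\theta'$, and we may replace $\theta$ by $\theta'$. Finally,
$$\partial_h\partial_i\omega_j=-\partial_h\partial_j\omega_i=\partial_j\partial_i\omega_h=-\partial_i\partial_h\omega_j,$$
which proves the last claim.
\end{proof}

This already settles the case $p=2$. There $m_L\leq3$ for all $L$, so each line $C_u$ carries at least $(n-1)/2$ singular points of $C$, all of which are zeros of $a_u$. Hence $3r<n\leq2r+3$. As $r$ is even and positive, we get $r=2$ and $n=7$, and every connecting line has three points. So $A$ is a subspace with seven points, $k=2$, and $r+1=N_2$.

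From now on $p$ is odd and $\theta$ is chosen as in Lemma \ref{lemKill}. We lift $\omega$ to the space in which $A$ lives.

\begin{lemma}\label{lemLift}
There is a primitive vector $\psi\in U\otimes S_{r+1}$ with the following properties.
\begin{enumerate}
\item[a)] $\pi(\psi)=\omega$, and $\psi|_{H_u}=a_uu$ for all $u\in A$.
\item[b)] $\sum_i\theta_i\,\partial_i\psi=0$.
\item[c)] All second partial derivatives of $\psi$ vanish.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z\in C$. The vectors $u\in A$ with $z\in C_u$ span a space of dimension at most $2$, on which $\pi$ is injective. So there is a linear map $\sigma_z:S_1\to U\otimes K$ with $\sigma_z(\ell_u)=u$ for all these $u$. The section $\sigma_z(\omega)$ of $U\otimes\OO_C(r+1)$ restricts to $a_uu$ on each line $C_u$ through $z$. We keep it on the complement of the remaining lines. Since $C$ is reduced, these local sections glue. The resulting global section lifts to some $\psi\in U\otimes S_{r+1}$, because $H^1(\OO_{\PP^2}(r+1-n))=0$. The vector $\pi(\psi)-\omega$ vanishes on $C$ and has degree less than $n$, so it is zero. This proves a), and $\psi$ is primitive because $\omega$ is.

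By Lemma \ref{lemKill} we have $\sum\theta_i\partial_i\omega=\theta\times\theta=0$. Hence the derivative of $a_u$ along $\theta$ vanishes on $H_u$. By a), the vector $\sum\theta_i\partial_i\psi$ vanishes on $C$. It has degree $2r<n$, which proves b).

Let $f$ be a coordinate of $\psi$ and let $q(v)=\sum_{i,j}v_iv_j\partial_i\partial_jf$. On $H_u$ the form $f$ is a constant multiple of $a_u$, whose second derivatives vanish by Lemma \ref{lemKill}. So $q(\theta)$ vanishes on $C$. It has degree $3r-1$, so it is zero. Moreover $\sum_ix_i\partial_i\partial_jf=r\,\partial_jf=0$ for all $j$. Thus $q$ vanishes on the span of $x$ and $\theta$, and $q=0$ by Lemma \ref{lemQuad}. As $p$ is odd, this proves c).
\end{proof}

Let $F$ be the function field of $\PP^2_K$. A homogeneous vector in $U\otimes S$ defines a vector in $U\otimes F$ up to a scalar, and all spans below are taken over $F$. A subspace $W\subset U\otimes F$ of dimension $j$ has a primitive homogeneous Pl\"ucker vector in $\bigwedge^jU\otimes S$, whose degree we call $\deg W$. Equivalently, $\deg W=-c_1(\mathcal W)$, where $\mathcal W\subset U\otimes\OO$ is the saturated subsheaf with generic fibre $W$. The intersection of two saturated subsheaves is saturated, while saturating their sum can only increase $c_1$. Hence
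\begin{equation}\label{eqSub}
\deg(W+W')+\deg(W\cap W')\leq\deg W+\deg W'.
\end{equation}

Let $\Phi(u\otimes f)=u\otimes f^p$ be the Frobenius map on $U\otimes F$, and similarly on $\bigwedge^jU\otimes S$. We write $\Phi W$ for the span of the image of $W$. Its Pl\"ucker coordinates are the $p$-th powers of those of $W$, so
\begin{equation}\label{eqFrob}
\dim\Phi W=\dim W,\qquad\deg\Phi W=p\deg W.
\end{equation}

The next lemma says that $\psi$ behaves like a Frobenius non-classical curve in the sense of St\"ohr and Voloch \cite{SV}: its Frobenius image lies on its tangent line.

\begin{lemma}\label{lemTangent}
The span $P$ of $\partial_1\psi,\partial_2\psi,\partial_3\psi$ has dimension $2$ and degree at most $r$. It contains both $\psi$ and $\Phi\psi$.
\end{lemma}

\begin{proof}
We have $\dim P\leq2$ by Lemma \ref{lemLift} b). Equality holds, since $\pi(P)$ is spanned by the vectors $v\times\theta$. As $p$ divides $r$, Euler's identity gives $\psi=\sum x_i\partial_i\psi\in P$.

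By Lemma \ref{lemLift} b) there is a bivector $\beta\neq0$, with coefficients in the fraction field of $S$, such that
$$\partial_2\psi\wedge\partial_3\psi=\theta_1\beta,\qquad\partial_3\psi\wedge\partial_1\psi=\theta_2\beta,\qquad\partial_1\psi\wedge\partial_2\psi=\theta_3\beta.$$
The vector $\theta$ is primitive, because $x\times\theta$ is. So the coefficients of $\beta$ are polynomials of degree $r$, and $\deg P\leq r$.

By Lemma \ref{lemLift} c), the coordinates of the vectors $\partial_i\psi$ are $p$-th powers. Hence $P=\Phi\Lambda$ for a two-dimensional subspace $\Lambda$, and $\deg\Lambda\leq r/p$ by \eqref{eqFrob}. Let $\lambda$ be the primitive Pl\"ucker vector of $\Lambda$. Since $\psi\in P$, we have $\psi\wedge\Phi\lambda=0$. Restricting to $H_u$ and using $a_u\neq0$, we find that $u\wedge\Phi\lambda$ vanishes on $H_u$. The vector $u$ is defined over $\F_p$, so
$$u\wedge\Phi\lambda=\Phi(u\wedge\lambda).$$
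Therefore $u\wedge\lambda$ vanishes on $H_u$, and so does $\psi\wedge\lambda$. This holds for all $u\in A$, and $\psi\wedge\lambda$ has degree at most $r+1+r/p\leq3r<n$. Hence $\psi\wedge\lambda=0$. This means that $\psi\in\Lambda$, and so $\Phi\psi\in P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
For $j\geq1$ let $W_j$ be the span of $\psi,\Phi\psi,\dots,\Phi^{j-1}\psi$, and let $d_j=\deg W_j$.

We claim that $\dim W_j=j$ for $j\leq k+1$. Suppose that $W_{j+1}=W_j$. Then $\Phi W_j=W_j$. So the reduced echelon basis of $W_j$, with respect to a basis of $U$, is fixed by $\Phi$, and $W_j=U'\otimes F$ for a subspace $U'\subset U$. Since $\psi\in W_j$, Lemma \ref{lemLift} a) gives $u\in U'$ for all $u\in A$. Hence $U'=U$, and the claim follows. In particular $d_{k+1}=0$.

We have $d_1=r+1$, since $\psi$ is primitive. By Lemma \ref{lemTangent} we have $W_2=P$, and therefore
$$d_1-d_2\geq1.$$
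Let $2\leq j\leq k$. Then $W_j+\Phi W_j=W_{j+1}$, so $W_j\cap\Phi W_j$ has dimension $j-1$. It contains $\Phi W_{j-1}$, so it equals $\Phi W_{j-1}$. By \eqref{eqSub} and \eqref{eqFrob} we obtain $d_{j+1}+pd_{j-1}\leq(1+p)d_j$, that is,
$$d_j-d_{j+1}\geq p\,(d_{j-1}-d_j).$$
Thus $d_j-d_{j+1}\geq p^{j-1}$ for $1\leq j\leq k$. Adding these inequalities gives
$$r+1=d_1-d_{k+1}\geq1+p+\dots+p^{k-1}=N_k.$$
\end{proof}

\section{Extremal sets and Beck's theorem}

The minimum defining $w$ in Theorem \ref{main} can come from a line, from a larger subspace, or from the term $n/3+1$. We give examples of each kind.

\begin{example}[Near-pencils]
If exactly $n-1$ points of $A$ are collinear, then $w=2$ and $b(A)=2n-3$. So equality holds in Theorem \ref{main}.
\end{example}

\begin{example}[Blocking sets in a plane]
Let $A\subset\PP^2(\F_p)$ be a set of $n\geq3p$ points which meets every line. Then $w=\nu(A)=p+1$ and
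$$b(A)=n(p+1)-(p^2+p+1)=w(n-w)+w-1.$$
\end{example}

\begin{example}[Pencils of hyperplanes]\label{exPencil}
Let $A\subset\PP^k(\F_p)$ be the union of $m$ hyperplanes of a pencil, where $4\leq m\leq p+1$. Then $n=mp^{k-1}+N_{k-1}\geq3N_k$ and $w=N_k$. The set $A$ meets each of the $N_{k+1}N_k/(p+1)$ lines of $\PP^k(\F_p)$, so $b(A)=nN_k-N_{k+1}N_k/(p+1)$. This exceeds the bound of Theorem \ref{main} by
$$\frac{(N_k-1)(N_k-p-1)}{p+1}<\frac{N_k^2}{p}.$$
So in every dimension the bound is attained up to a factor $1+1/p$.
\end{example}

\begin{example}[Monomial configurations]
Let $m$ divide $p-1$. Let $A\subset\PP^2(\F_p)$ consist of the coordinate points $e_i$ and the points $e_i-\zeta e_j$ with $i<j$ and $\zeta^m=1$. Then $n=3m+3$ and $w=n/3+1=m+2$. The connecting lines are the three coordinate lines with $m+2$ points each, $m^2$ further lines with three points, and $3m$ lines with two points. Hence
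$$b(A)=2m^2+6m+3=w(n-w)+w-1.$$
\end{example}

We now turn Theorem \ref{main} into bounds for the number of connecting lines.

\begin{proposition}\label{propCount}
Let $v$ be a real number with $1\leq v\leq\min\{\nu(A),n/3\}$. Then
$$b(A)\geq v(n-v),\qquad t(A)\geq\frac47v^2,$$
and some point of $A$ lies on at least $\frac67v$ connecting lines.
\end{proposition}

\begin{proof}
The bound in Theorem \ref{main} increases with $w$ for $w\leq(n+1)/2$, which gives the first claim. Write $b=b(A)$, $t=t(A)$ and $y=v/n\leq1/3$, so that $b\geq n^2y(1-y)$. By \eqref{eqPairs} we have $\sum(m_L-1)^2\leq n^2-b$. The Cauchy--Schwarz inequality gives
$$t\geq\frac{b^2}{n^2-b}\geq\frac{(1-y)^2}{1-y+y^2}\,v^2,\qquad\frac1n\sum_Lm_L=\frac{b+t}n\geq\frac{nb}{n^2-b}\geq\frac{1-y}{1-y+y^2}\,v.$$
Both fractions in $y$ decrease on $[0,1/3]$, and their values at $1/3$ are $4/7$ and $6/7$. Finally, $\frac1n\sum m_L$ is the average number of connecting lines through a point of $A$.
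\end{proof}

\begin{corollary}\label{corBeck}
Let $A\subset\PP^k(\F_p)$ be a set of $n\geq3$ points.
\begin{enumerate}
\item[a)] If $t(A)<\frac4{63}n^2$, then there is a subspace $\Pi$ of positive dimension with
$$N_{\dim\Pi}+|A\setminus\Pi|\leq\frac12\sqrt{7\,t(A)}.$$
\item[b)] If no hyperplane contains more than $2n/3$ points of $A$, then
$$t(A)\geq\frac47\min\{n/3,N_k\}^2,$$
and some point of $A$ lies on at least $\frac67\min\{n/3,N_k\}$ connecting lines.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Proposition \ref{propCount} with $v=\min\{\nu(A),n/3\}$. In case a) the hypothesis excludes $v=n/3$, so $v=\nu(A)$. In case b) we have $v\geq\min\{n/3,N_k\}$.
\end{proof}

\begin{remark}
The space $\PP^k(\F_p)$ has at most $N_k^2$ lines. So every set satisfies $t(A)\leq\min\{n,N_k\}^2$, and no point lies on more than $\min\{n,N_k\}$ connecting lines. Thus part b) gives the correct order of magnitude for all $n$, $k$ and $p$. We do not claim that the constants $4/7$ and $6/7$ are optimal.
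\end{remark}

\section{On the dimension of Sylvester--Gallai configurations}

\begin{definition}
A set $A$ is a \textbf{Sylvester--Gallai configuration} if $m_L\geq3$ for every connecting line $L$.
\end{definition}

Let $A$ be such a configuration spanning $\PP^k(\F_p)$. A point of $A$ outside a proper subspace $\Pi$ is joined to the points of $A\cap\Pi$ by distinct lines, so $|A\cap\Pi|\leq(n-1)/2$. Consequently
\begin{equation}\label{eqNuSG}
\nu(A)\geq\min\{N_k,n/2\}.
\end{equation}
When the connecting lines are long, Proposition \ref{propCount} applies at once.

\begin{corollary}\label{corLong}
If $A$ spans $\PP^k(\F_p)$, where $k\geq2$, and every connecting line has at least $m\geq5$ points, then $n>(m-2)N_k$.
\end{corollary}

\begin{proof}
Otherwise \eqref{eqNuSG} allows us to take $v=n/(m-2)$ in Proposition \ref{propCount}. This gives $b(A)\geq n^2(m-3)/(m-2)^2>n^2/m$. But $b(A)\leq n(n-1)/m$ by \eqref{eqPairs}.
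\end{proof}

The sets of Example \ref{exPencil} satisfy this hypothesis and have fewer than $mN_k$ points. Our last result allows lines with three or four points.

\begin{theorem}\label{thmSG}
Let $A$ be a Sylvester--Gallai configuration of $n$ points spanning $\PP^k(\F_p)$. Then $n\geq p^{k-9}$. If $p\geq31$, then $n\geq p^{k-3}$.
\end{theorem}

Following Kelly \cite{Kelly}, we project from points of $A$ in order to make the connecting lines longer. For $u\in A$, let $A/u\subset\PP^{k-1}(\F_p)$ be the image of $A\setminus\{u\}$ under the projection from $u$. It is again a spanning Sylvester--Gallai configuration. A connecting line of $A/u$ with $m$ points corresponds to a plane section of $A$ in which $u$ lies on exactly $m$ connecting lines.

\begin{lemma}\label{lemPlane}
Let $B\subset\PP^2(\F_p)$, let $L_1,\dots,L_m$ be the connecting lines through a point $u\in B$, where $m\geq3$, and let $X_i=(B\cap L_i)\setminus\{u\}$. Assume that $X_1$ contains two points such that every connecting line through one of them, other than $L_1$, has $m$ points. Then $|X_i|=p$ for all $i\geq2$.
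\end{lemma}

\begin{proof}
Take $L_1$ as the line at infinity, and let $i,j\geq2$ be distinct. By the hypothesis, the projection from each of the two given points maps $X_i$ bijectively onto $X_j$. The affine lines $L_i$ and $L_j$ are parallel, so these projections are two different translations. Hence $X_i$ is invariant under a non-zero translation of $L_i$, and such a translation has order $p$.
\end{proof}

Consider a chain $A_0=A$, $A_j=A_{j-1}/u_j$, with $u_j\in A_{j-1}$ and $j\leq k-1$. The \emph{weight} of a point of $A_j$ is the number of points of $A$ that are mapped to it. For $j\geq1$ it is the sum of the weights of its preimages in $A_{j-1}$. We call a point of $A_j$ \emph{heavy} if its weight is at least $p^{j-1}$.

\begin{lemma}\label{lemHeavy}
With this notation the following hold.
\begin{enumerate}
\item[a)] A point of $A_j$ on a connecting line with exactly three points has weight at least $p^j$.
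\item[b)] For $j\geq1$, a connecting line of $A_j$ with at most four points has at least three heavy points.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $j$. Claim a) is trivial for $j=0$, and claim b) is trivial for $j=1$. Consider a connecting line of $A_j$ with points $y_1,\dots,y_m$, and let $X_i\subset A_{j-1}$ be the preimage of $y_i$. Each $X_i$ has at least two points. A line joining points of two different sets $X_i$ contains at least $3$ and at most $m$ points of $A_{j-1}$.

If $m=3$, then Lemma \ref{lemPlane} applies with any $X_i$ in the role of $X_1$. So each $X_i$ has $p$ points. All of them lie on lines with three points, and a) follows by induction.

For b) it remains to treat the case $m=4$, $j\geq2$. Suppose that $y_1$ and $y_2$ are not heavy. By a) for $A_{j-1}$, no point of $X_1\cup X_2$ lies on a line with three points. Applying Lemma \ref{lemPlane} first to $X_1$ and then to $X_2$, we get $|X_1|=|X_2|=p$. So each of these two sets contains a point of weight less than $p^{j-2}$. The line joining these two points contradicts b) for $A_{j-1}$.
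\end{proof}

\begin{proof}[Proof of Theorem \ref{thmSG}]
If $p\leq3$, then $A_{k-1}$ is a line with at most four points. Lemma \ref{lemHeavy} b) gives $n\geq3p^{k-2}$.

Let $p\geq5$. Put $j=2$ if $p\geq31$, and $j=8$ otherwise. In both cases
\begin{equation}\label{eqJ}
p^{j-1}>\sqrt6\,(7/2)^j.
\end{equation}
We have to show that $n\geq p^{k-j-1}$. Suppose not. Then $k\geq j+2$. For any chain as above and any $i\leq j$, the set $A_i$ spans $\PP^{k-i}(\F_p)$ and has $n_i\leq n<N_{k-i}$ points. By \eqref{eqNuSG}, Proposition \ref{propCount} applies to $A_i$ with $v=n_i/3$. So we can choose the chain with $n_{i+1}\geq\frac27n_i$ for all $i<j$, and moreover
$$b(A_j)\geq\frac29n_j^2.$$

Let $h$ be the number of heavy points of $A_j$. The weights add up to at most $n$, so by \eqref{eqJ}
$$h\leq\frac n{p^{j-1}}\leq\frac{(7/2)^j}{p^{j-1}}\,n_j<\frac{n_j}{\sqrt6}.$$
By Lemma \ref{lemHeavy} b), each connecting line of $A_j$ with at most four points contains at least three pairs of heavy points. So there are at most $h^2/6$ such lines. The difference $(m-1)-m(m-1)/5$ is at most $4/5$ for $m\in\{3,4\}$, and at most $0$ for $m\geq5$. Using \eqref{eqPairs} we conclude that
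$$b(A_j)\leq\frac{n_j^2}5+\frac45\cdot\frac{h^2}6<\Big(\frac15+\frac1{45}\Big)n_j^2=\frac29n_j^2,$$
a contradiction.
\end{proof}

\begin{example}[Cones over the Hesse configuration]\label{exHesse}
Let $p\equiv1\pmod3$. The nine flexes of the Fermat cubic form a Sylvester--Gallai configuration in $\PP^2(\F_p)$. For $k\geq3$, let $A\subset\PP^k(\F_p)$ be the set of all points of the cone over it, with a vertex of dimension $k-3$. A connecting line of $A$ either lies in $A$ or projects bijectively onto a connecting line of the nine flexes. So $A$ is a spanning Sylvester--Gallai configuration, and
$$n=9p^{k-2}+N_{k-2}<10\,p^{k-2}.$$
\end{example}

Thus the exponent $k-3$ in Theorem \ref{thmSG} is within $1$ of the best possible. We have not closed this last gap.

\begin{question}
Is there an absolute constant $c>0$ such that every Sylvester--Gallai configuration spanning $\PP^k(\F_p)$ has at least $cp^{k-2}$ points?
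\end{question}

\end{document}
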